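# Infinitely many periodic orbits near a Hamiltonian equilibrium point in any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a Hamiltonian with $n\ge2$ degrees of freedom near a nondegenerate minimum and ask which Taylor series force infinitely many periodic orbits on the nearby energy surfaces. If the frequencies satisfy at most one resonance relation, we give the exact answer: every small energy surface carries infinitely many periodic orbits, unless the surfaces are symplectic ellipsoids to infinite order. For arbitrary frequencies, a dense set of small energies carries infinitely many periodic orbits, unless the Birkhoff–Gustavson normal form is a function of the quadratic part. Both exceptions are necessary. For a real-analytic well that ends at nondegenerate saddles, the density statement holds with no condition on the frequencies or on the normal form. The periodic orbits are never assumed to be nondegenerate.

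## 1. Introduction

Let $H$ be a smooth Hamiltonian with $n\ge2$ degrees of freedom and a nondegenerate local minimum of value $0$. In suitable canonical coordinates $z\in\mathbb C^n$,
$$H=H_2+\mathcal O_3,\qquad H_2=\alpha\cdot I,\qquad I_l=\tfrac12|z_l|^2,\qquad \alpha_l>0,$$
where $\mathcal O_k$ stands for a smooth function of size $O(|z|^k)$. The Hamiltonian vector field is $i\nabla H$, and $\lambda=\frac12\langle iz,dz\rangle$ is the Liouville form. For small $E>0$, the component $\Sigma_E$ of $H^{-1}(E)$ near the origin is a strictly convex sphere. Weinstein [W] showed that it carries at least $n$ periodic orbits. There are exactly $n$ if $H=H_2$ and all ratios $\alpha_k/\alpha_l$, $k\ne l$, are irrational. We want to know when the Taylor series of $H$ forces infinitely many.

For $n=2$, Hofer, Wysocki and Zehnder [HWZ] proved that the number of periodic orbits is two or infinite. Hryniewicz, Momin and Salomão [HMS] showed that a non-resonant Hopf link forces the second alternative. Grotta-Ragazzo, Liu and Salomão [GLS] then gave lists of sufficient conditions on the normal form for such a link to exist at all small energies, with additional symmetries when $\alpha_2/\alpha_1$ is an integer. Their paper is our starting point. Three-dimensional Reeb flows with exactly two periodic orbits are described in [CGHHL], and a local rigidity theorem for them under a Diophantine condition is given in [DR].

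For $n\ge3$, linking numbers are not available. The classical tool is the Birkhoff–Lewis theorem [BL], which needs a nondegenerate twist and the absence of low-order resonances. Çineli, Ginzburg and Gürel proved an "$n$ or infinity" theorem for dynamically convex hypersurfaces that are centrally symmetric [CGG1] or lie in $\mathbb R^6$ [CGG2]. It assumes that all periodic orbits are nondegenerate, which cannot be read from a Taylor series. Without that assumption, they described the filtered symplectic homology of a dynamically convex hypersurface with finitely many periodic orbits [CGG1]. This description is our main outside input. We show that it rigidifies the normal form, order by order.

### 1.1. Main results

Let $\mathcal M=\{k\in\mathbb Z^n:k\cdot\alpha=0\}$ be the resonance module. A smooth function $K$ on $\mathbb C^n\setminus0$ is called *homogeneous* if $K(rz)=r^2K(z)$ for $r>0$. Norms of such functions are taken on the unit sphere. A *homogeneous symplectomorphism* is a symplectomorphism of $\mathbb C^n\setminus0$ that commutes with positive dilations.

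Let $K_\epsilon$ be the homogeneous function equal to $1$ on $\epsilon^{-1}\Sigma_{\epsilon^2}$. This family extends smoothly to $\epsilon=0$, with $K_0=H_2$. We say that $H$ is **ellipsoidal to infinite order** if, for every $N$, there are a family of homogeneous symplectomorphisms $\Phi_\epsilon$, smooth up to $\epsilon=0$, and a polynomial curve $\omega(\epsilon)\in\mathbb R^n$ such that
$$K_\epsilon\circ\Phi_\epsilon=\omega(\epsilon)\cdot I+O(\epsilon^N).$$
This property depends only on the Taylor series of $H$.

**Theorem 1.1.** *Assume that $\mathcal M$ has rank at most one.*

1. *If $H$ is not ellipsoidal to infinite order, then $\Sigma_E$ carries infinitely many periodic orbits for every sufficiently small $E>0$.*
2. *If $H$ is ellipsoidal to infinite order, then some smooth Hamiltonian with the same Taylor series has exactly $n$ periodic orbits on each of a sequence of levels $E_j\to0$.*

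The rank assumption is automatic for $n=2$. In general it excludes only a countable union of subspaces of codimension two in the space of frequencies. No Diophantine condition is needed.

The next theorem gives explicit conditions that apply whatever the rank of $\mathcal M$.

**Theorem 1.2.** *Assume that one of the following holds in some canonical coordinates.*

1. *$H=h(I)+\mathcal O_{2N+1}$ for a polynomial $h$, and no polynomial curve $\omega$ satisfies*
$$h(I)=\omega(h(I))\cdot I+O(|I|^{N+1}).\tag{1.1}$$
2. *All ratios $\alpha_k/\alpha_l$, $k\ne l$, are irrational, and $H=g(H_2)+\Gamma+\mathcal O_{N+1}$. Here $g$ is a polynomial and $\Gamma\ne0$ is a homogeneous polynomial of odd degree $N$ with $\{H_2,\Gamma\}=0$.*

*Then $\Sigma_E$ carries infinitely many periodic orbits for every sufficiently small $E>0$.*

When $\mathcal M=0$, it follows that $H$ is ellipsoidal to infinite order exactly when its Birkhoff normal form satisfies (1.1) for all $N$. For $N=2$, equation (1.1) says that $\alpha\cdot I$ divides the quadratic part of $h$. For $n=2$ this is the equation $\Omega_2=0$ in the notation of [GLS].

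We call $H$ **formally harmonic** if a formal canonical change of coordinates, tangent to the identity, turns its Taylor series into a power series in $H_2$. Let $\mathcal E_\infty$ be the set of energies $E$ for which $\Sigma_E$ carries infinitely many periodic orbits.

**Theorem 1.3.** *Let the frequencies be arbitrary.*

1. *If $H$ is not formally harmonic, then $\mathcal E_\infty$ is dense in some interval $(0,E_0)$.*
2. *If $H$ is formally harmonic, then some smooth Hamiltonian with the same Taylor series has exactly $n$ periodic orbits on every level in a sequence of open intervals accumulating at $0$.*

For analytic systems, a global hypothesis can replace all normal form computations. Let $D_E$ be the component of $\{H<E\}$ that contains the minimum.

**Theorem 1.4.** *Let $H$ be real-analytic on $\mathbb R^{2n}$ or on a cotangent bundle, with a nondegenerate local minimum of value $0$. Assume that, for some $E_*>0$, the set $D_{E_*}$ has compact closure and contains no other critical point. Assume also that $\partial D_{E_*}$ contains at least one critical point, and that all critical points on it are nondegenerate of Morse index one. Then $\mathcal E_\infty$ is dense in some interval $(0,E_0)$.*

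For example, Theorem 1.4 applies to $\frac12|p|^2+\frac12\sum\alpha_l^2q_l^2+V_3(q)$, for all frequencies and every cubic form $V_3\neq0$ whose lowest nonzero equilibria are nondegenerate.

**Remark 1.5.** In Theorem 1.3, "dense" cannot be replaced by "all". Take a generic analytic curve $\omega$ and define $h$ by $h=\omega(h)\cdot I$. Then $h$ is not formally harmonic, but $\mathcal E_\infty$ is countable. We do not know whether Theorem 1.1(1) holds when $\mathcal M$ has rank two or more.

The proofs observe the flow for the time that the first nonlinear term needs to have an effect of order one. During that time the linear flow fills a torus. In the limit we obtain a family of Hamiltonians whose reduced action functionals have homology spheres as sublevel sets. Borel's formula for torus actions locates the parameters at which these spheres change dimension. Where $n$ changes coincide, every orbit of the limit system is periodic. This last step is modelled on the spectral characterization of Besse flows in [GGM]. The use of homogeneous generating functions goes back to Givental [Gi].

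Section 2 recalls normal forms and the reduced action functional. Section 3 proves the rigidity of the limit problem. Section 4 passes from this problem to $H$ and proves Theorems 1.1–1.3. Section 5 treats analytic wells. The appendix compares our functional with Clarke's.

## 2. Birkhoff–Gustavson normal forms and the action functional

The torus $T^n$ acts diagonally on $\mathbb C^n$, and the flow of $\xi\cdot I$ is $z\mapsto e^{it\xi}z$. Let $T_\alpha$ be the closure of $\{e^{it\alpha}\}$. It has dimension $n-\operatorname{rank}\mathcal M$.

By the normal form theorem [Gu] and Borel's lemma, there is a local symplectomorphism $\Psi$, tangent to the identity, such that the Taylor series of $H\circ\Psi$ is $T_\alpha$-invariant. Then $H\circ\Psi$ differs from its $T_\alpha$-average by a flat function. Hence, in these coordinates, all Taylor coefficients of $K_\epsilon$ at $\epsilon=0$ are $T_\alpha$-invariant.

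This change of coordinates does not affect the property of being ellipsoidal to infinite order. Indeed, $\Psi_\epsilon(z)=\epsilon^{-1}\Psi(\epsilon z)$ maps one rescaled energy surface to the other. The form $\Psi_\epsilon^*\lambda-\lambda$ is exact and vanishes at $\epsilon=0$. Moser's argument corrects $\Psi_\epsilon$, smoothly in $\epsilon$, to a map of the surfaces that preserves $\lambda$. Its radial extension is a homogeneous symplectomorphism.

### 2.1. The reduced action functional

Let $G(t,z)$ be $1$-periodic in $t$ and homogeneous in $z$. Put $A=-i\,d/dt$ and
$$\mathcal A_G(z)=\tfrac12\langle Az,z\rangle-\int_0^1G(t,z)\,dt,\qquad z\in H^{1/2}(\mathbb R/\mathbb Z,\mathbb C^n).$$
Call $R$ *admissible* if $R\min\alpha_l>\sup\|\nabla_z^2G\|$. Split $H^{1/2}=W^-\oplus V\oplus W^+$ by placing the mode $e^{2\pi ikt}e_l$ in $W^-$, $V$ or $W^+$ according as $2\pi k/\alpha_l$ lies below, in or above $[-R,R]$.

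The functional is strongly convex along $W^+$ and strongly concave along $W^-$. For $v\in V$, let $w(v)\in W^-\oplus W^+$ be its saddle point. It is the fixed point of the $L^2$-contraction $w\mapsto A^{-1}\Pi\nabla G(v+w)$, where $\Pi$ projects onto $V^\perp$. Define
$$f_G(v)=\mathcal A_G(v+w(v)),\qquad X_G=\{v\in S:f_G(v)<0\},$$
where $S$ is the unit sphere of $V$. This is the reduction of Amann and Zehnder [AZ]. It has the following properties.

- The function $f_G$ is $C^1$ and positively homogeneous of degree two. Its critical points correspond, by $v\mapsto v+w(v)$, to the $1$-periodic solutions of $G$.
- If $G_j\to G$ in $C^2$ with respect to $z$, uniformly in $t$, then $f_{G_j}\to f_G$ in $C^1(S)$.
- The map $w$ is equivariant, and $f_G$ is invariant, under the elements of $T^n$ that preserve $G$. The same holds for time shifts if $G$ is autonomous.

Call $G$ *regular* if it has no nonzero $1$-periodic solution. By Euler's identity, this means that $0$ is a regular value of $f_G|_S$. Regularity and the homotopy type of $X_G$ then persist under small perturbations of $G$.

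By a *homology sphere* we mean a space with the $\mathbb F_2$-homology of a sphere. The empty set counts as a sphere of dimension $-1$. A homology sphere of finite homotopy type is also a rational homology sphere of the same dimension.

## 3. Rigidity of the limit Hamiltonians

In this section, $T\subset T^n$ is a subtorus whose Lie algebra $\mathfrak t\subset\mathbb R^n$ contains $\alpha$, and $P$ is a homogeneous $T$-invariant function. We call $P$ **$T$-spherical** if $X_G$ is a homology sphere for every regular Hamiltonian of the form
$$G=\xi\cdot I+sP,\qquad \xi\in\mathfrak t,\quad s>0,\tag{3.1}$$
and every admissible $R$. We write $G_\mu=G+\mu H_2$.

**Lemma 3.1.** *For $G$ as in (3.1), the set of $\mu$ for which $G_\mu$ is not regular has measure zero. It is discrete if $P$ is real-analytic.*

*Proof.* For $x\in\{H_2=1\}$, the time-one map of $G_\mu$ is $\psi(x,\mu)=e^{i\mu\alpha}\phi_G^1(x)$. It satisfies $\psi^*\lambda=\lambda+d\mu$. Hence every solution of $\psi(x,\mu)=x$ is a critical point of $\mu-\frac12\langle ix,\psi(x,\mu)\rangle$, with critical value $\mu$. Sard's theorem gives the first claim. The second holds because an analytic function has finitely many critical values on a compact set. ∎

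### 3.1. The index formula

The rational subspace $\mathfrak t$ contains a vector with positive integer entries. This vector generates a circle in $T$ that acts with finite stabilizers on $S$ and on $S^{2n-1}$. Let $\operatorname{ind}$ be the Fadell–Rabinowitz index of this circle, with rational coefficients [FR]. It is monotone under equivariant maps and subadditive, and every compact invariant set has a neighborhood of the same index. By the Gysin sequence, an invariant rational homology sphere has odd dimension $2d-1$ and index $d$.

Write $l\sim l'$ if $\eta_l/\alpha_l=\eta_{l'}/\alpha_{l'}$ for all $\eta\in\mathfrak t$. For an equivalence class $\sigma$, denote this common value by $\eta_\sigma$. If $l\sim l'$, then $\alpha_{l'}/\alpha_l$ is rational. Let $d_0$ be a common denominator of all these ratios.

For $\varrho\in\mathbb R$, let $\mathbb C^{\sigma,\varrho}$ be the span of those $e_l$, $l\in\sigma$, for which $\varrho\alpha_l\in2\pi\mathbb Z$. Put
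$$Y_{\sigma,\varrho}(a)=\{x\in\mathbb C^{\sigma,\varrho}:|x|=1,\ P(x)>aH_2(x)\}.$$

**Lemma 3.2.** *If $P$ is $T$-spherical and $G=\xi\cdot I+sP$ is regular, then*
$$\operatorname{ind}X_G=\sum_\sigma\sum_{|\varrho|\le R}\operatorname{ind}Y_{\sigma,\varrho}\Big(\frac{\varrho-\xi_\sigma}{s}\Big).\tag{3.2}$$

*Proof.* The torus $\mathbb T=S^1\times T$ acts on loops, the first factor by time shifts. It has no fixed points in $S$. The set $X_G$ is equivariantly homotopy equivalent to the compact manifold $\{f_G\le0\}\cap S$.

We use Borel's formula [Bo, Ch. XIII]. If a torus acts without fixed points on a compact rational homology sphere $X$, with finitely many orbit types, then the fixed set $X^{\mathbb H}$ of each subtorus is a rational homology sphere. Moreover,
$$\dim X+1=\sum_{\mathbb H}(\dim X^{\mathbb H}+1),$$
where the dimensions are homological and $\mathbb H$ runs over the subtori of codimension one. Thus $\operatorname{ind}X_G=\sum_{\mathbb H}\operatorname{ind}X_G^{\mathbb H}$.

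The mode $e^{2\pi ikt}e_l$ has weight $(\theta,\eta)\mapsto2\pi k\theta+\eta_l$. Two such weights are proportional exactly when $l\sim l'$ and $k/\alpha_l=k'/\alpha_{l'}$. So the nonzero fixed spaces of the subtori $\mathbb H$ in the full loop space are
$$V_{\sigma,\varrho}=\{t\mapsto e^{it\varrho\alpha}x:x\in\mathbb C^{\sigma,\varrho}\}.$$
Such a space lies in $V$ if $|\varrho|\le R$ and is orthogonal to $V$ otherwise. For $v\in V_{\sigma,\varrho}\subset V$, equivariance gives $w(v)=0$. Therefore
$$f_G(v)=(\varrho-\xi_\sigma)H_2(x)-sP(x),$$
and (3.2) follows. ∎

The function $a\mapsto\operatorname{ind}Y_{\sigma,0}(a)$ is non-increasing and goes from $|\sigma|$ to $0$. List its jump points, with multiplicity and in any order, as $b_l$, $l\in\sigma$. Define
$$\beta=(\alpha_1b_1,\dots,\alpha_nb_n).$$
If $\sigma=\{l\}$, then $b_l=P(e_l)/H_2(e_l)$.

**Theorem 3.3.** *Let $P$ be $T$-spherical. If $\xi\in\mathfrak t$, $s>0$ and $\xi+s\beta\in2\pi d_0\mathbb Z^n$, then the time-one map of $G=\xi\cdot I+sP$ is the identity.*

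*Proof.* For $l\in\sigma$, put $\varrho_l=\xi_\sigma+sb_l=(\xi_l+s\beta_l)/\alpha_l$. The choice of $d_0$ gives $\mathbb C^{\sigma,\varrho_l}=\mathbb C^{\sigma,0}$. Take $R>\max|\varrho_l|$ admissible for all $G_\mu$ with $|\mu|\le1$.

Apply (3.2) to $G_\mu$. Every summand is non-decreasing in $\mu$. The summand $(\sigma,\varrho_l)$ equals $\operatorname{ind}Y_{\sigma,0}(b_l-\mu/s)$, so at $\mu=0$ it jumps by the multiplicity of $b_l$ in its class. Distinct values of $b_l$ in a class give distinct summands. Hence
$$\operatorname{ind}X_{G_{\mu_+}}-\operatorname{ind}X_{G_{\mu_-}}\ge n\tag{3.3}$$
whenever $\mu_-<0<\mu_+$ are small and $G_{\mu_\pm}$ are regular. By Lemma 3.1, such $\mu_\pm$ exist arbitrarily close to $0$.

Let $Z$ be the critical set of $f_G|_S$ at level $0$. For small $\delta>0$, the equivariant deformation lemma and the properties of the index give
$$\operatorname{ind}\{f_G\le\delta\}\le\operatorname{ind}\{f_G\le-\delta\}+\operatorname{ind}Z.$$
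For $\mu_\pm$ close enough to $0$, we have $X_{G_{\mu_+}}\subset\{f_G\le\delta\}$ and $\{f_G\le-\delta\}\subset X_{G_{\mu_-}}$. So (3.3) implies $\operatorname{ind}Z\ge n$.

Taking normalized initial values maps $Z$ equivariantly into $F=\operatorname{Fix}(\phi_G^1)\cap S^{2n-1}$. Thus $\operatorname{ind}F\ge n$. The quotient of $S^{2n-1}$ by our circle is a connected orientable orbifold of dimension $2n-2$. Its proper closed subsets have no rational Čech cohomology in that degree. Hence a proper closed invariant subset of $S^{2n-1}$ has index at most $n-1$, and $F=S^{2n-1}$. ∎

**Corollary 3.4.** *Let $P$ be $T$-spherical.*

1. *If $\beta\in\mathfrak t$, in particular if $T=T^n$, then $P=\beta\cdot I$.*
2. *If $\dim T=n-1$, there is a homogeneous symplectomorphism $\Phi$ such that $P\circ\Phi$ and all $(\eta\cdot I)\circ\Phi$, $\eta\in\mathfrak t$, are linear in $I$.*

*Proof.* (1) Take $\xi=-s\beta$ in Theorem 3.3. The flow of $P-\beta\cdot I$ is then trivial at every time $s>0$, so this homogeneous function vanishes.

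(2) We may assume that $P$ is not of the form $\eta\cdot I$ with $\eta\in\mathfrak t$. By (1), $\beta\notin\mathfrak t$. The half-space $\mathfrak t+\mathbb R_{>0}\beta$ therefore meets $2\pi d_0\mathbb Z^n$. By Theorem 3.3, some $\xi\cdot I+sP$ generates a circle action that commutes with $T$. Together they generate an effective action of an $n$-torus on the contact sphere $\{H_2=1\}$. This action contains the Reeb flow, so the sphere becomes a contact toric manifold of Reeb type.

Such a manifold is determined, up to equivariant contactomorphism, by its moment cone [L1, Theorem 2.18]. Its fundamental group is the quotient of the integer lattice by the span of the primitive facet normals. Its second homotopy group has rank equal to the number of facets minus $n$. Both facts are proved in [L2]. Since these groups vanish for $S^{2n-1}$, the normals form a basis of the lattice. So the action is equivalent to the standard one. The equivalence lifts to a homogeneous symplectomorphism $\Phi$ that matches the moment maps. ∎

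### 3.2. Hamiltonians that depend only on the actions

**Proposition 3.5.** *If $P$ is real-analytic, $T^n$-invariant and $T$-spherical, then $P$ is linear in $I$, whatever the dimension of $T$.*

*Proof.* Suppose not. Choose a minimal coordinate subspace $\mathbb C^r$ on which $P$ is not linear in $I$. Homogeneity gives $r\ge2$. This subspace is the fixed set of an element of $T^n$ of order at most two. By Smith theory, $X_{G|\mathbb C^r}$ is a homology sphere for every regular $G$ as in (3.1). From now on we work in $\mathbb C^r$.

Subtract from $P$ the linear function that agrees with it on the axes. The difference vanishes on the boundary of the simplex $\Delta=\{I\ge0:\alpha\cdot I=1\}$, but not identically. It keeps an interior extremum after any small linear perturbation, so its gradient along $\Delta$ covers an open set. By Sard's theorem, $\nabla_I^2P$ has rank $r-1$, with kernel $\mathbb RI$, on a nonempty open subset of the interior of $\Delta$.

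On that subset, $(I,a)\mapsto a\alpha+\nabla_IP(I)$ is a local diffeomorphism. We can therefore choose $I^0$, $a$ and $s>0$ with $s(a\alpha+\nabla_IP(I^0))\in2\pi\mathbb Z^r$. Put $G=s(aH_2+P)$. The torus $\{I=I^0\}$ consists of $1$-periodic solutions of $G$. The periodic solutions of the linearized equation are spanned by the $r$ angular directions and the radial direction. These loops avoid the origin, so $f_G$ is smooth near them, by the implicit function theorem in $H^1$. They give a nondegenerate critical manifold $\mathcal T\cong T^r$ of $f_G|_S$ at level $0$.

By Lemma 3.1, there is $\delta>0$ such that $G_\mu$ is regular on $\mathbb C^n$ for $0<|\mu|\le\delta$. Since $\partial_\mu f_{G_\mu}<0$, the equation $f_{G_\mu}(v)=0$ defines a $C^1$ function $\mu(v)$ on $\overline X_{G_\delta}\setminus X_{G_{-\delta}}$. Its only critical value is $0$, and $\mathcal T$ is a nondegenerate component of its critical set. By Morse–Bott theory, $H_*(\overline X_{G_\delta},\overline X_{G_{-\delta}};\mathbb F_2)$ contains a shifted copy of $H_*(T^r;\mathbb F_2)$ as a direct summand. So its dimension is at least $4$. For a pair of homology spheres this dimension is at most $2$, a contradiction. ∎

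## 4. Infinitely many periodic orbits for $H$

Call a homogeneous function $K$ a *convex pseudo-rotation* if its Hessian is positive definite and $\{K=1\}$ carries finitely many periodic orbits. The flow of $K$ on this surface is the Reeb flow of $\lambda$, and it is dynamically convex [HWZ]. A closed orbit, possibly iterated, is *visible* if its local $S^1$-equivariant symplectic homology over $\mathbb Q$ is nonzero.

**Theorem 4.1** (Çineli–Ginzburg–Gürel [CGG1, Theorems C and E, Corollary D]). *Let $K$ be a convex pseudo-rotation. Its visible orbits have distinct periods $c_1<c_2<\cdots$. The local equivariant homology of the $k$-th one is $\mathbb Q$, in degree $n-1+2k$. For every $\tau>0$, the filtered symplectic homology $SH^{<\tau}(\{K\le1\})$ is one-dimensional over every field. If $c_k<\tau<c_{k+1}$, then over $\mathbb Q$ it lies in degree $n+2k$.*

In particular, $c_k$ is the $k$-th Gutt–Hutchings capacity of $\{K\le1\}$ [GH]. These capacities $c_k(K)$ are defined for all positive homogeneous $K$, and each is the period of a closed orbit. They are non-increasing in $K$ and satisfy $c_k(rK)=c_k(K)/r$. Hence they depend continuously on $K$.

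The following consequence of Theorem 4.1 is proved in the appendix.

**Lemma 4.2.** *Let $K$ be a convex pseudo-rotation, let $\tau>c_1(K)$ and $\kappa\in\mathbb Z^n$, and put*
$$G(t,z)=\tau K(e^{2\pi it\kappa}z)-2\pi\kappa\cdot I.\tag{4.1}$$
*Assume that $G$ is regular, that $R$ is admissible, and that $2\pi\kappa_l>R\alpha_l$ for all $l$. Then $X_G$ is a homology sphere of dimension $2k-1-u$. Here $k$ is the number of capacities $c_i(K)$ below $\tau$, and $u$ depends only on $\kappa$, $R$ and $\alpha$.*

### 4.1. The passage to the limit

**Proposition 4.3.** *Let $\omega(\epsilon)=\sum_{d<m}\omega_d\epsilon^d$, with $\omega_0=\alpha$. Let $T$ be the smallest subtorus of $T^n$ whose Lie algebra contains all the $\omega_d$. Suppose that $\epsilon_j\to0^+$, that the functions*
$$K^j=\omega(\epsilon_j)\cdot I+\epsilon_j^mP_j$$
*are convex pseudo-rotations, and that $P_j$ converges in $C^2$ to a homogeneous $T$-invariant function $P$. Then $P$ is $T$-spherical.*

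*Proof.* Consider the subgroups
$$\Lambda_j=\{(e^{i\tau\omega(\epsilon_j)},\tau\epsilon_j^m):\tau\in\mathbb R\}\subset T\times\mathbb R.$$
Let $\Lambda$ be the set of points whose distance to $\Lambda_j$ tends to zero. It is a closed subgroup, and the distances tend to zero uniformly on its compact subsets. We claim that $\Lambda=T\times\mathbb R$.

Let $T_d$ be the torus generated by $\omega_0,\dots,\omega_d$, and let $T_{-1}$ be trivial. Assume that $T_{d-1}\times0\subset\Lambda$, and take $\tau=a\epsilon_j^{-d}$ with $a\in\mathbb R$. Up to a factor in $T_{d-1}$ and an error that tends to zero, the corresponding point of $\Lambda_j$ is $(e^{ia\omega_d},0)$ if $d<m$, and $(1,a)$ if $d=m$. By the uniformity just noted, the factor can be cancelled by an element of $\Lambda_j$, again up to an error that tends to zero. The claim follows by induction on $d$.

Thus, given $\xi\in\mathfrak t$ and $s>0$, there are $\tau_j\to\infty$ and $\kappa_j\in\mathfrak t\cap\mathbb Z^n$ such that
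$$\tau_j\omega(\epsilon_j)-2\pi\kappa_j\to\xi,\qquad\tau_j\epsilon_j^m\to s.\tag{4.2}$$
All entries of $\kappa_j$ tend to $+\infty$. The Hamiltonians (4.1) associated with $(K^j,\tau_j,\kappa_j)$ are
$$G_j=(\tau_j\omega(\epsilon_j)-2\pi\kappa_j)\cdot I+\tau_j\epsilon_j^mP_j(e^{2\pi it\kappa_j}z).$$
Since $P$ is $T$-invariant, they converge to $G=\xi\cdot I+sP$ in $C^2$ with respect to $z$, uniformly in $t$. If $G$ is regular, then so is $G_j$ for large $j$, and $X_G\simeq X_{G_j}$. Now apply Lemma 4.2. ∎

### 4.2. Hamiltonians with at most one resonance

*Proof of Theorem 1.1.* (1) Suppose that $\Sigma_{\epsilon_j^2}$ has finitely many periodic orbits for a sequence $\epsilon_j\to0^+$. We prove the following statement for every $m\ge1$. After composition with a smooth family of homogeneous symplectomorphisms,
$$K_\epsilon=\omega(\epsilon)\cdot I+\epsilon^mP+O(\epsilon^{m+1}),\qquad\deg\omega<m,\tag{4.3}$$
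where $\alpha:=\omega(0)$ has positive entries, $\dim T_\alpha\ge n-1$, and all Taylor coefficients of $K_\epsilon$ are $T_\alpha$-invariant. The vector $\alpha$ may change from one step to the next.

Section 2 gives the case $m=1$. Assume (4.3), and let $T$ be as in Proposition 4.3. For large $j$, the function $K_{\epsilon_j}$ is $C^2$-close to $\alpha\cdot I$, so it is a convex pseudo-rotation. There are three cases.

If $T=T_\alpha=T^n$, then $P$ is linear by Proposition 4.3 and Corollary 3.4(1).

If $T=T_\alpha$ has dimension $n-1$, then $P$ is $T$-spherical, and we compose with the map $\Phi$ of Corollary 3.4(2). All terms through order $m$ become linear. We have $H_2\circ\Phi=\alpha'\cdot I$ with $\alpha'$ positive. All Taylor coefficients are now invariant under $\Phi^{-1}T_\alpha\Phi=T_{\alpha'}$.

Otherwise $T_\alpha\ne T=T^n$. Let $\omega_d$ be the first coefficient outside the Lie algebra of $T_\alpha$, so that $1\le d<m$. Let $\bar P$ be the $T^n$-average of $P$. On $T_\alpha$-invariant functions, the flow of $\omega_d\cdot I$ acts periodically, through the circle $T^n/T_\alpha$. Integration along this flow gives a homogeneous $T_\alpha$-invariant function $F$ with
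$$d(\omega_d\cdot I)(i\nabla F)=\bar P-P.$$
Compose $K_\epsilon$ with the time-$\epsilon^{m-d}$ map of $F$. The terms of order below $d$ commute with $F$ and do not change. The remaining terms change by $\epsilon^m(\bar P-P)+O(\epsilon^{m+1})$. So we may assume that $P=\bar P$. Then $P$ is linear by Proposition 4.3 and Corollary 3.4(1).

In each case we obtain (4.3) for $m+1$. Hence $H$ is ellipsoidal to infinite order.

(2) Apply the definition with $N=j+1$, take $\epsilon_j<\epsilon_{j-1}/2$ small enough, and perturb $\omega(\epsilon_j)$ slightly to a non-resonant vector. This gives homogeneous functions $K^j$ with exactly $n$ periodic orbits on each level and with $\|K^j-K_{\epsilon_j}\|_{C^j}\le\epsilon_j^j$. Put $r_j=(K^j/K_{\epsilon_j})^{1/2}$. Choose a cutoff $\chi$ supported in $(\frac12,2)$ and equal to $1$ near $1$. The map
$$\Theta(z)=\Big(1+\sum_j\chi(H_2(z)/\epsilon_j^2)\,(r_j(z)-1)\Big)z$$
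is a local diffeomorphism that differs from the identity by a flat map. For large $j$, it sends $\{K^j=\epsilon_j^2\}$ onto $\Sigma_{\epsilon_j^2}$. So $H\circ\Theta$ is the required Hamiltonian. ∎

### 4.3. Explicit conditions on the normal form

Suppose that $H=g(H_2)+\Gamma+\mathcal O_{m+3}$, where $g$ is a polynomial and $\Gamma$ is a $T_\alpha$-invariant homogeneous polynomial of degree $m+2\ge3$. After dividing $K_\epsilon$ by a positive function of $\epsilon$, we have
$$K_\epsilon=H_2+\epsilon^mP_\epsilon,\qquad P_0=P:=\Gamma/H_2^{m/2},\tag{4.4}$$
with $P_\epsilon$ smooth in $\epsilon$.

*Proof of Theorem 1.2.* Suppose that the levels with finitely many periodic orbits accumulate at $0$.

(1) Let $K^0(I,E)$, with $E=\epsilon^2$, be the family of homogeneous functions associated with $h$. It is analytic, and $K_\epsilon=K^0(I,\epsilon^2)+O(\epsilon^{2N-1})$. By Propositions 4.3 and 3.5, applied inductively, the Taylor coefficients of $K_\epsilon$ through order $2N-2$ are linear in $I$. Thus $K^0(I,E)=\omega(E)\cdot I+O(E^N|I|)$ for a polynomial curve $\omega$. Since $K^0(I,h(I))=h(I)$, we obtain (1.1), a contradiction.

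(2) The function $P$ in (4.4) is $T_\alpha$-spherical by Proposition 4.3. All classes $\sigma$ are singletons, because the ratios of the frequencies are irrational. On each coordinate axis, $\Gamma$ is odd and rotation invariant, hence zero. So $\beta=0$. Corollary 3.4(1) gives $P=0$, a contradiction. ∎

### 4.4. Hamiltonians with arbitrary resonances

In the next two lemmas, $K_\epsilon$ is a smooth family of convex pseudo-rotations over an open interval $J$, and $c_k(\epsilon)=c_k(K_\epsilon)$.

**Lemma 4.4.** *For any $k$ and $l$, the ratio $c_k/c_l$ is constant on some open subinterval of $J$.*

*Proof.* Fix $\epsilon$ first. We show that $qc_k$ is one of the $c_i$ for every large prime $q$. Write the $k$-th visible orbit as the $r$-th iterate of a prime orbit with return map $F$. The Euler characteristic of its local equivariant homology is the signed count of good orbits in a nondegenerate perturbation. By [GG], it equals, up to sign,
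$$\chi_r=\frac1r\sum_{d\mid r}\varphi(r/d)\,\iota(F^d),$$
where $\iota$ is the fixed point index and $\varphi$ is Euler's function. Theorem 4.1 gives $\chi_r\ne0$. For a large prime $q$, no map $dF^d$ with $d\mid r$ has a nontrivial $q$-th root of unity as an eigenvalue. Since $q$ is odd, $\iota(F^{qd})=\iota(F^d)$ by [SS]. Also $\varphi(qr/d)=(q-1)\varphi(r/d)$. Hence $\chi_{qr}=\chi_r\ne0$, and the $qr$-th iterate is visible.

Let $B_M$ be the set of $\epsilon\in J$ for which $qc_k$ and $qc_l$ are among the $c_i$ for all primes $q\ge M$. These sets are closed in $J$, because $c_i\to\infty$ locally uniformly. They cover $J$, so by Baire's theorem one of them contains an open interval $J'$. The $c_i$ are continuous and strictly increasing in $i$. Therefore, for primes $q,q'\ge M$, we have $qc_k=c_i$ and $q'c_l=c_{i'}$ on $J'$, with $i$ and $i'$ independent of $\epsilon$.

Quotients of large primes are dense in $(0,\infty)$. If $c_k/c_l$ were not constant on $J'$, it would take such a value $q'/q$ somewhere. At that point $c_i=c_{i'}$, so $i=i'$. Then $c_k/c_l=q'/q$ on all of $J'$, a contradiction. ∎

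The next lemma is the usual locality argument for spectral invariants.

**Lemma 4.5.** *Suppose that $\partial_\epsilon\log K_\epsilon|_{\epsilon_0}>\nu$ along all closed orbits of $K_{\epsilon_0}$ of period $c_k(\epsilon_0)$. Then*
$$c_k(\epsilon)\le e^{-\nu(\epsilon-\epsilon_0)}c_k(\epsilon_0)$$
*for $\epsilon>\epsilon_0$ close to $\epsilon_0$. The same holds with the inequalities in the hypothesis and the conclusion reversed.*

*Proof.* Choose a dilation-invariant cutoff $\chi$, equal to $1$ near these orbits and supported where the inequality in the hypothesis holds. For $\epsilon>\epsilon_0$ close to $\epsilon_0$,
$$\tilde K:=\chi K_\epsilon+(1-\chi)e^{\nu(\epsilon-\epsilon_0)}K_{\epsilon_0}\ge e^{\nu(\epsilon-\epsilon_0)}K_{\epsilon_0}.$$
Every $K$ on the segment from $K_\epsilon$ to $\tilde K$ is $C^2$-close to $K_{\epsilon_0}$. By compactness, its closed orbits of period $c_k(K)$ lie in the interior of $\{\chi=1\}$, where $K=K_\epsilon$. So $c_k(K)$ lies in the countable set of periods of $K_\epsilon$, and is therefore constant along the segment. Thus $c_k(\epsilon)=c_k(\tilde K)$, and monotonicity gives the claim. The reversed case is identical. ∎

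*Proof of Theorem 1.3.* (1) Let $\Gamma$ be the first homogeneous term of the normal form that is not a constant multiple of a power of $H_2$. Then (4.4) holds, and $P/H_2$ is not constant. If the conclusion fails, there are open intervals $J_j$, tending to $0$, on which all $K_\epsilon$ are convex pseudo-rotations. Choose $\epsilon_j\in J_j$.

By Proposition 4.3, $P$ is $T_\alpha$-spherical. The numbers $b_l$ are not all equal, since otherwise Corollary 3.4(1) would make $P$ a multiple of $H_2$. Choose two of them, $b>b'$. Fix $s>0$ so small that the Hessians of $s(P-bH_2)$ and $s(P-b'H_2)$ have norm below $2\pi$. By Wirtinger's inequality, all $1$-periodic solutions of these two Hamiltonians are constant.

Take $\tau_j$ and $\kappa_j$ as in (4.2), with $\xi=0$. If $\mu_j\to\mu$ and $\epsilon_j'/\epsilon_j\to1$, the Hamiltonians (4.1) associated with $(K_{\epsilon_j'},\tau_j+\mu_j,\kappa_j)$ converge to
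$$\mu H_2+sP.\tag{4.5}$$
By (3.2), the index of $X_{\mu H_2+sP}$ increases strictly as $\mu$ crosses $-sb$, and also as it crosses $-sb'$. Apply Lemma 4.2 at regular values of $\mu$ on both sides of these two points. The number $u$ is the same on both sides, so a capacity must lie in between. We obtain indices $k_j$ and $l_j$ with
$$c_{k_j}(\epsilon_j)-\tau_j\to-sb,\qquad c_{l_j}(\epsilon_j)-\tau_j\to-sb'.$$
Shrink $J_j$ around $\epsilon_j$ so that these limits, and $\epsilon/\epsilon_j\to1$, hold uniformly for $\epsilon\in J_j$.

Let $x_j$ be any point on a closed orbit in $\{K_{\epsilon_j'}=1\}$ of period $c_{k_j}(\epsilon_j')$, with $\epsilon_j'\in J_j$. By (4.5), every limit point $x$ of the $x_j$ lies on a $1$-periodic solution of $s(P-bH_2)$. So $x$ is a critical point of $P-bH_2$, and Euler's identity gives $P(x)=bH_2(x)$. Thus $P/H_2\to b$ uniformly on these orbits. Likewise, $P/H_2\to b'$ uniformly on the orbits of period $c_{l_j}$.

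Finally,
$$\partial_\epsilon\log K_\epsilon=m\epsilon^{m-1}\big(P/H_2+O(\epsilon)\big).$$
For large $j$, Lemma 4.5 now shows that $c_{k_j}/c_{l_j}$ strictly decreases to the right of every point of $J_j$. This contradicts Lemma 4.4.

(2) In suitable smooth canonical coordinates, $H$ differs by a flat function from $g(H_2)$, with $g$ smooth. Take $\chi$ as in Section 4.2, and vectors $\eta_j$ with $|\eta_j|<2^{-j^2}$ and $\alpha+\eta_j$ non-resonant. Then
$$g\Big(H_2+\sum_j\chi(8^jH_2)\,\eta_j\cdot I\Big)$$
has the same Taylor series as $H$. For large $j$, its levels near $g(8^{-j})$ are non-resonant ellipsoids. ∎

## 5. Real-analytic wells

The argument continues an identity between volume and action up to the critical energy. The idea of comparing these two quantities comes from the three-dimensional volume formula in [CGHHL]. Let $v(E)$ be the symplectic volume of $D_E$. Under the assumptions of Theorem 1.4, it is analytic on $(0,E_*)$.

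**Lemma 5.1.** *As $E\to E_*^-$, the derivative $v'(E)$ stays bounded and $v^{(n)}(E)\to+\infty$.*

*Proof.* Put $\eta=E_*-E$. Near each critical point on $\partial D_{E_*}$, choose Morse coordinates with $H=E_*-x^2+|y|^2$, $y\in\mathbb R^{2n-1}$. Locally, $D_{E_*}$ consists of one or both of the cones $\pm x>|y|$. By a partition of unity, $v$ is the sum of a function smooth up to $E_*$ and at least one term of the form
$$\int_{x>0,\ |y|^2<x^2-\eta}\psi\,dx\,dy=\int_{\sqrt\eta}^\infty(x^2-\eta)^{n-1/2}\,\psi_0(x,x^2-\eta)\,dx.$$
Here $\psi$ and $\psi_0$ are smooth, positive at the origin, and compactly supported in $x$. For $k\le n$, the $k$-th derivative of this term with respect to $E$ is
$$\int_{\sqrt\eta}^\infty(x^2-\eta)^{n-k-1/2}\,\psi_k(x,x^2-\eta)\,dx,\qquad\psi_k(0,0)>0.$$
For $k=1$ this is bounded, since $n\ge2$. For $k=n$ it tends to $+\infty$ logarithmically. ∎

*Proof of Theorem 1.4.* By Theorem 1.3, we may assume that $H$ is formally harmonic. Then, in an analytic Darboux chart, $H$ differs by a flat function from $H^0=g(H_2)\circ\Psi^{-1}$. Here $g$ is smooth and $\Psi$ is a smooth symplectomorphism tangent to the identity.

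Let $\alpha_n$ be the largest frequency and $r$ its multiplicity. Split $\mathbb C^n=\mathbb C^{n-r}\times\mathbb C^r$ accordingly, with first projection $\pi'$. Let $\phi^t_\epsilon$ be the flow of $H_\epsilon(z)=\epsilon^{-2}H(\epsilon z)$. For $x\in S^{2r-1}$, consider the equations
$$H_\epsilon(z)=1,\qquad\pi'(\phi_\epsilon^\tau(z)-z)=0,\qquad\langle\phi_\epsilon^\tau(z)-z,(0,ix)\rangle=0$$
for $\tau$ and $z=(z',\varrho x)$, with $\varrho>0$. At $\epsilon=0$ they have a solution with $z'=0$ and $\tau=2\pi/\alpha_n$. It is nondegenerate because $0<\alpha_l/\alpha_n<1$ for $l\le n-r$. So it continues analytically in $(x,\epsilon)$, and the residual $\phi_\epsilon^\tau(z)-z$ is analytic.

For $H^0$, the corresponding residual vanishes, because $\Psi(0\times\mathbb C^r)$ is filled with periodic orbits. So the residual for $H$ is flat in $\epsilon$, hence zero. If $r\ge2$, every small energy surface contains a $(2r-1)$-sphere of periodic points, and we are done.

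Suppose that $r=1$. We obtain a family of periodic orbits $\gamma_E$, with action $a(E)$ and period $a'(E)$. For $H^0$ and its corresponding family,
$$v(E)=Ca(E)^n,\qquad\text{and the transverse multipliers are }e^{\pm2\pi i\alpha_l/\alpha_n},\ l<n,\tag{5.1}$$
where $C>0$ is a constant. For $H$, the volume, the action and the characteristic polynomial of the linearized return map are analytic in $\epsilon=\sqrt E$. They agree with those of $H^0$ up to flat terms. So (5.1) also holds for $H$ at small energies.

Continue $\gamma_E\subset\partial D_E$ analytically to a maximal interval $(0,E_1)\subset(0,E_*)$. Then (5.1) persists on this interval. By Lemma 5.1, the periods $a'(E)$ stay bounded as $E\to E_1$. A subsequence of the orbits therefore converges to a closed orbit at energy $E_1$. The limit has positive action, so it is not constant. Its transverse multipliers are those in (5.1), and none of them is $1$. By the implicit function theorem, the family extends analytically across $E_1$.

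It follows that $E_1=E_*$ and that $v=Ca^n$ extends analytically across $E_*$. This contradicts Lemma 5.1. ∎

## Appendix A. Clarke's dual functional

*Proof of Lemma 4.2.* The substitution $z=e^{2\pi it\kappa}\zeta$ gives $\mathcal A_{\tau K}(z)=\mathcal A_G(\zeta)$. In particular, $\tau$ is not a period of $K$. Put $Q=\tau K$, and let $Q^*$ be its Legendre transform. On the space $L_0^2$ of loops with zero mean, define
$$\mathcal C(y)=\int_0^1Q^*(y)\,dt-\tfrac12\langle A^{-1}y,y\rangle.$$
The set $\{\mathcal C<0\}$ is the open cone over the sublevel set, at level $\tau$, of Clarke's normalized dual functional.

Building on [AK], Matijević [Ma, Theorem C.1] proved that
$$H_*(\{\mathcal C<0\};\mathbb F_2)\cong SH^{+,<\tau}_{*+n+1}(\{K\le1\};\mathbb F_2).$$
He states this for nondegenerate $K$. Since $\tau$ is not a period, both sides are unchanged by a small perturbation of $K$, so the isomorphism holds here too.

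By Theorem 4.1 and universal coefficients, $SH^{<\tau}$ over $\mathbb F_2$ is one-dimensional, in degree $n+2k$, where $k\ge1$. The constant orbits contribute one class, in degree $n$. So the exact sequence for positive symplectic homology shows that $SH^{+,<\tau}$ has one generator in each of the degrees $n+1$ and $n+2k$. Thus $\{\mathcal C<0\}$ is a homology sphere of dimension $2k-1$.

We compare this set with $X_G$ by a duality in the spirit of [To]. We repeatedly use one fact. If a function is convex in one variable and its minimizer depends continuously on the others, then minimizing in that variable preserves the homotopy type of the set where the function is negative. Below, the continuity always follows from uniform strong convexity.

Let $E^+$ and $E^-$ be the closed spans in $H^{1/2}$ of the Fourier modes with positive and with non-positive frequency. Let $y_-$ be the negative-frequency part of $y$. For $z\in E^+$ and $y\in L_0^2$, put
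$$\mathcal L(z,y)=\tfrac12\langle Az,z\rangle-\langle z,y\rangle+\int_0^1Q^*(y)\,dt-\tfrac12\langle A^{-1}y_-,y_-\rangle.$$
This function is strongly convex in each variable separately, and $\min_z\mathcal L=\mathcal C(y)$. Moreover,
$$\min_y\mathcal L(z,y)=\mathcal B(z):=\max_{e\in E^-}\mathcal A_Q(z+e).$$
Indeed, Fenchel's inequality and completion of a square give $\mathcal L(z,y)\ge\mathcal A_Q(z+e)$ for all $y$ and $e$. Equality holds for the maximizing $e$ and $y=\nabla Q(z+e)$, whose non-positive-frequency part is $Ae$. Hence $\{\mathcal C<0\}\simeq\{\mathcal B<0\}$.

In the variable $\zeta$, the assumption on $\kappa$ gives splittings $E^+=U\oplus V\oplus W^+$ and $W^-=E^-\oplus U$. The real dimension $u$ of $U$ is finite and depends only on $\kappa$, $R$ and $\alpha$. The function $\mathcal B$ is strongly convex along $W^+$ and strongly concave along $U$. Minimizing along $W^+$ gives a homogeneous function $B$ on $U\oplus V$ with $\{B<0\}\simeq\{\mathcal B<0\}$.

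The function $B$ is strongly concave along $U$, and the saddle point property gives $\max_UB=f_G$. Also $B<0$ on $U\setminus0$. So the intersections of $\{B\ge0\}$ and $\{f_G\ge0\}$ with the respective unit spheres are homotopy equivalent. Alexander duality in these two spheres gives
$$\tilde H_*(X_G;\mathbb F_2)\cong\tilde H_{*+u}(\{B<0\};\mathbb F_2).$$
Therefore $X_G$ is a homology sphere of dimension $2k-1-u$. ∎

## References

[AK] A. Abbondandolo, J. Kang, *Symplectic homology of convex domains and Clarke's duality*, Duke Math. J. 171 (2022).

[AZ] H. Amann, E. Zehnder, *Periodic solutions of asymptotically linear Hamiltonian systems*, Manuscripta Math. 32 (1980).

[BL] G. D. Birkhoff, D. C. Lewis, *On the periodic motions near a given periodic motion of a dynamical system*, Ann. Mat. Pura Appl. 12 (1934).

[Bo] A. Borel, *Seminar on Transformation Groups*, Ann. of Math. Studies 46, Princeton, 1960.

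[CGG1] E. Çineli, V. L. Ginzburg, B. Z. Gürel, *Closed orbits of dynamically convex Reeb flows: towards the HZ- and multiplicity conjectures*, to appear in Ann. of Math., arXiv:2410.13093.

[CGG2] E. Çineli, V. L. Ginzburg, B. Z. Gürel, *On the Hofer–Zehnder conjecture for Reeb flows without symmetry*, arXiv:2611.17542.

[CGHHL] D. Cristofaro-Gardiner, U. Hryniewicz, M. Hutchings, H. Liu, *Contact three-manifolds with exactly two simple Reeb orbits*, Geom. Topol. 27 (2023).

[DR] *Diophantine local rigidity for Reeb flows with two simple orbits*, arXiv:2612.48774.

[FR] E. Fadell, P. Rabinowitz, *Generalized cohomological index theories for Lie group actions with an application to bifurcation questions for Hamiltonian systems*, Invent. Math. 45 (1978).

[GG] V. L. Ginzburg, Y. Gören, *Iterated index and the mean Euler characteristic*, J. Topol. Anal. 7 (2015).

[GGM] V. L. Ginzburg, B. Z. Gürel, M. Mazzucchelli, *On the spectral characterization of Besse and Zoll Reeb flows*, Ann. Inst. H. Poincaré C 38 (2021).

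[GH] J. Gutt, M. Hutchings, *Symplectic capacities from positive $S^1$-equivariant symplectic homology*, Algebr. Geom. Topol. 18 (2018).

[Gi] A. Givental, *Nonlinear generalization of the Maslov index*, Adv. Soviet Math. 1 (1990).

[GLS] C. Grotta-Ragazzo, L. Liu, P. A. S. Salomão, *Non-resonant Hopf links near a Hamiltonian equilibrium point*, arXiv preprint, March 2025.

[Gu] F. Gustavson, *On constructing formal integrals of a Hamiltonian system near an equilibrium point*, Astron. J. 71 (1966).

[HMS] U. Hryniewicz, A. Momin, P. A. S. Salomão, *A Poincaré–Birkhoff theorem for tight Reeb flows on $S^3$*, Invent. Math. 199 (2015).

[HWZ] H. Hofer, K. Wysocki, E. Zehnder, *The dynamics on three-dimensional strictly convex energy surfaces*, Ann. of Math. 148 (1998).

[L1] E. Lerman, *Contact toric manifolds*, J. Symplectic Geom. 1 (2003).

[L2] E. Lerman, *Homotopy groups of K-contact toric manifolds*, Trans. Amer. Math. Soc. 356 (2004).

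[Ma] S. Matijević, *Positive ($S^1$-equivariant) symplectic homology of convex domains, higher capacities, and Clarke's duality*, arXiv:2410.13673.

[SS] M. Shub, D. Sullivan, *A remark on the Lefschetz fixed point formula for differentiable maps*, Topology 13 (1974).

[To] J. F. Toland, *Duality in nonconvex optimization*, J. Math. Anal. Appl. 66 (1978).

[W] A. Weinstein, *Normal modes for nonlinear Hamiltonian systems*, Invent. Math. 20 (1973).
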